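# A Cardy–Smirnov theorem for confetti percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the planar dead leaves model with leaves coloured black or white by fair coins. We prove that its crossing probabilities converge to Cardy's formula in every Jordan quadrilateral. The result covers disks and squares, as well as unbounded random leaves whose law has the symmetries of the square and whose diameter has a moment of order greater than two. The proof develops a form of colour switching that only has to hold in the scaling limit.

## 1 Introduction

In confetti percolation, black and white leaves fall on the plane according to a space-time Poisson process, and every point takes the colour of the first leaf covering it. Benjamini and Schramm [2] asked whether the critical probability is $1/2$. Hirsch [5] proved this for squares and Müller [10] for disks; see [1] for random radii. Here we determine the limiting crossing probabilities at the critical point. Let $\mathbb P^\lambda$ be the law of the model with fair colours and leaves scaled by $\lambda$.

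**Theorem 1.** *Assume (L1)–(L3) of Section 2. Let $D$ be a bounded Jordan domain with distinct boundary points $a,b,c,d$ in counterclockwise order. Let $\varphi$ map $D$ conformally onto an equilateral triangle of side $1$, sending $a,c,d$ to the vertices. Then*
$$\lim_{\lambda\to0}\mathbb P^\lambda\big(\text{a black path in }\overline D\text{ joins the arcs }ab\text{ and }cd\big)=|\varphi(b)-\varphi(a)|.$$

This is Cardy's formula [4] in Carleson's form. Smirnov [13] proved it for the triangular lattice. A recent preprint of OpenAI [11] proves it for Poisson–Voronoi percolation. Both proofs use exact identities for independent colourings of the faces of a trivalent planar map. Confetti percolation is not of this type, since the visible part of a leaf can be disconnected, even for disks. For the same reason distinct clusters need not occur disjointly, so the usual proofs of arm estimates do not apply.

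Theorem 1 also allows very slow decay of correlations. For disks whose radius has tail $t^{-2-\beta}$, the covariance of the colours decays like $|z|^{-\beta}$, and every $\beta>0$ is permitted. By contrast, for Gaussian-type disorder a change of universality class is predicted when $\beta<3/2$ [15].

We briefly describe the argument. We use Smirnov's observable in the form of Khristoforov and Smirnov [7], in which an interface ends at a movable defect. Moving the defect is a local perturbation, which we split into "charged" perturbations and their complex conjugates. Charged perturbations do not change the observable, and they satisfy a Bessel-type inequality. Using this inequality, we find a scale at which the spatial average of a charged perturbation acts as a derivative $b\cdot\nabla$. This yields the Cauchy–Riemann equation.

Four ideas come from [11]: the three-leg cancellation in Lemma 7, the use of complementary components of loops as Hilbert space coordinates, the use of stationarity to make closed sums small, and the plan of comparing such sums with displacements. We use no result of [11] as an input. Lemma 2 builds on Garban's four-arm argument [12, Appendix B] in the form of [14], and Lemma 4 is a version of Kesten's arm separation [6].

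Section 2 contains the definitions and Section 3 the arm estimates. The Bessel-type inequality is proved in Section 4 and Theorem 1 in Section 5. The comparison with a derivative is deferred to Section 6. Our result concerns crossing probabilities; convergence of interfaces is not treated.

## 2 Notation and basic definitions

### 2.1 The model

Distances are in the supremum norm unless stated otherwise. Let $B(x,r)$ be the closed square of radius $r$ about $x$, and $A(x;r,R)$ the closed annulus between two such squares. We omit $x$ when $x=0$. Put $\tau=e^{2\pi i/3}$.

Let $K$ be a random compact set that contains the origin and is the closure of a Jordan domain. We assume:

- (L1) The law of $K$ is invariant under the symmetries of the square.
- (L2) The length of $\partial K$ is at most a fixed multiple of $\operatorname{diam}K$. This is automatic for convex leaves.
- (L3) $\mathbb E(\operatorname{diam}K)^{2+\beta}<\infty$ for some $\beta>0$.

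Centres and arrival times $(z,t)$ form a Poisson process of intensity $\lambda^{-2}dz\,dt$ on $\mathbb R^2\times[0,\infty)$. Each carries an independent leaf $z+\lambda K$ and an independent fair colour.

Choose $\theta>0$ with $(1-2\theta)(2+\beta)>2$ and put $\delta=\lambda^\theta$. By (L3), the expected number of leaves of diameter greater than $\delta^2$ that meet a given bounded set tends to zero. **From now on all such leaves are discarded.**

Almost surely, two leaf boundaries meet in finitely many points and cross there, and no three meet. This follows from the area formula for $(u,v)\mapsto u-v$ on $\partial K\times\partial K'$. Hence the colours are separated by disjoint simple curves, called *interfaces*. Both colours are regarded as closed sets. A monochromatic path can be pushed off the interfaces, and then neither an interface nor a path of the other colour crosses it.

A *chord* of a square is an interface arc that lies in its interior except for its two ends. Let $N(x;r,R)$ be the number of interface arcs crossing $A(x;r,R)$. These arcs cut the annulus into *sectors*, each containing one crossing cluster.

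The model has the following properties.

- (A1) It is invariant under translations, the symmetries of the square and exchange of colours.
- (A2) The colouring of a set is determined by the leaves meeting it.
- (A3) Black-increasing events are positively correlated [9, Theorem 20.4].
- (A4) Rectangles of a given aspect ratio are crossed the long way with probability bounded below, uniformly in their size and in $\delta$.

For (A4) we use [8, Theorem 1]. It states that, for positively associated bond percolation on $\mathbb Z^2$ with the lattice symmetries, the long crossing probability is bounded below by a homeomorphic function of the short one, and this function depends only on the aspect ratio. Apply it to the entirely black edges of a lattice whose mesh tends to zero. The limiting short crossing probability is at least $1/2$.

Constants $c,C>0$ may change from line to line and never depend on $\delta$. By (A2)–(A4), for $r\ge\delta^2$,
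$$\mathbb P(\text{a monochromatic path crosses }A(r,R))\le C(r/R)^c.\tag{1}$$
In particular, all clusters are bounded. Unless stated otherwise, all radii below exceed a large multiple of $\delta$.

Let $E$ be a black-increasing event determined by the leaves centred in a bounded set. By (A3) and Strassen's theorem, there is a Markov kernel that turns the law of these leaves into their conditional law given $E$, while only adding black leaves and deleting white ones. We call its application *forcing* $E$. The resulting law has density at most $1/\mathbb P(E)$. White-increasing events are forced in the same way.

### 2.2 Defects

A *cut* is a polygonal path $p$ from $x$ to $y$, where $y=\infty$ is allowed. Inside each leaf not containing $x$ or $y$, start from its centre and reverse its colour whenever $p$ is crossed. The *twisted interfaces* are the resulting colour boundaries, not counting $p$. An odd number of them enter $B(x,\delta)$. In that square we join one to $x$ and pair the others without crossings, by a fixed rule. We do the same at $y$. We obtain disjoint loops and one *defect path* $\gamma$ from $x$ to $y$.

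Suppose we replace $p$ by another cut $p'$ with the same ends, and flip the leaves whose centres are enclosed, modulo two, by $p+p'$. This preserves the interfaces. It also preserves the law, even conditionally on the uncoloured leaves. A *twisted variable* is a function of the leaves and the cut that is invariant under these changes and under a global flip. We write $\mathbb P_{x,y}$ for the twisted model and $\mathbb P_x=\mathbb P_{x,\infty}$. In a square away from the defects it agrees with the untwisted model.

Under $\mathbb P$, or under $\mathbb P_x$ with $x\in B(\rho/2)$, continue the arcs crossing $A(\rho,2\rho)$ inwards. They are paired without crossings inside $B(2\rho)$, except that under $\mathbb P_x$ one *free* arc ends at $x$. This is the *link pattern* $\pi_\rho$. Let $\mathcal F_\rho$ be generated by the leaves not contained in $B(\rho)$.

## 3 Arm estimates

### 3.1 Crossing numbers, four arms and boundary arms

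**Lemma 2.** *For $q\ge1$ and $\kappa>1$ we have $\mathbb E N(r,\kappa r)^q\le C_{q,\kappa}$. Moreover,*
$$\mathbb P(N(r,R)\ge4)\le C(r/R)^{1+c}.$$

*Proof.* Let $X$ count the white clusters of $B(4R)$ that meet both $\partial B(4R)$ and $B(3R)$. Then $X\le1+N(3R,4R)$, and blackening inside $B(3R)$ can only increase $X$.

Let $r=\varepsilon R\ge4\delta^2$, and take non-overlapping squares $B(x_j,r)\subset B(2R)$. Forcing a black or a white circuit in $A(x_j;r/4,r/2)$ changes $X$ to $X_j^+\ge X$ or $X_j^-\le X$. Let $g_j$ be the indicator of a black circuit minus that of a white one. Then $\mathbb Eg_j=0$ and
$$\mathbb E[(X_j^+)^q-(X_j^-)^q]\le C\,\mathbb E[X^qg_j].$$

Reveal the leaves centred outside the squares. Then reveal, one at a time, the squares within distance $\delta^2$ of a known white path from $\partial B(4R)$. This determines $X$. Thus $\sum_j\mathbb E[X^qg_j]=\mathbb E[X^qM]$, where $M$ is the sum of $g_j$ over the revealed squares. This is a sum of martingale differences, and square $j$ is revealed only if a white path crosses $A(x_j;2r,R/2)$. By (1), the second moment of $M$ given the leaves centred outside $B(2R)$ is at most $C\varepsilon^{-2+c}$. Hence
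$$\sum_j\mathbb E[(X_j^+)^q-(X_j^-)^q]\le C\varepsilon^{-1+c}\,\mathbb E(1+N(3R,4R))^q.\tag{2}$$

Let $Y\le X$ count those of the clusters that reach $B(R)$, and let $n_j$ of them meet $B(x_j,r/4)$. Then $X^q-(X_j^-)^q\ge Y^{q-1}(n_j-1)$. Use sixteen shifted grids of squares, so that altogether $\sum n_j\ge cY/\varepsilon$. There are at most $C\varepsilon^{-2}$ squares, so (2) gives
$$\mathbb EY^q\le(C/\varepsilon)^q+C\varepsilon^c\,\mathbb E(1+N(3R,4R))^q.$$

Put $a(R)=\mathbb E(1+N(R/4,4R))^q$. After forcing a black circuit in $A(R/4,R/2)$, the value of $Y$ is at least half the original $N(R/4,4R)$. Also, every arc crossing $A(3R,4R)$ crosses one of boundedly many translates of $A(R/40,4R/10)$. Therefore
$$a(R)\le C_{q,\varepsilon}+C_q\varepsilon^c a(R/10)\qquad(R\ge4\delta^2/\varepsilon).$$

For $R$ of order $\delta^2/\varepsilon$, bound the crossing number by means of the total perimeter of the leaves that hit $B(4R)$ before it is covered. By (L2) this gives $a(R)\le C_{q,\varepsilon}\delta^{-m}$, with $m\ge1$ independent of $\varepsilon$. Choose $\varepsilon$ with $C_q\varepsilon^c\le10^{-m}$. Iteration yields $a(R)\le C+C(\delta/R)^m$, and the moment bound follows by covering.

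Finally, if four arcs cross $A(x_j;r/4,6R)$, the black circuit separates two white arms which the white circuit joins. Then $X_j^+-X_j^-\ge1$, and (2) with $q=1$ gives the four-arm bound. ∎

By covering, the moment bound also holds for annuli surrounding a defect.

**Lemma 3.** *Given $\kappa,\varepsilon>0$, there is $\eta>0$ such that the following holds with probability at least $1-\varepsilon$. For no $z\in\partial B(R)$ is $A(z;\eta R,\kappa R)$ crossed by two disjoint interface arcs lying both inside, or both outside, $B(R)$.*

*Proof.* Take $R=1$. Neighbourhoods of the corners are handled by (1), so we may decrease $\kappa$ and work in a half-plane. Let $u$ be the probability that two disjoint arcs cross $A(\eta,\kappa)$ in the upper half-plane. By a union bound it suffices to show $u=o(\eta)$.

With probability at least $u/2$, there is a black crossing between two white ones. Force a white circuit in $A(\eta,2\eta)$. It follows that the following event $E_z$ has probability at least $cu$: some black cluster of $B(z,\kappa)$ joins $B(z,3\eta)$ to the boundary and has no point more than $2\eta$ below $z$.

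Consider $z\in\eta\mathbb Z^2\cap B(\kappa/8)$. If $E_z$ occurs, the height of $z$ is within $3\eta$ of the minimal height of a black cluster of $B(\kappa/2)$ that crosses $A(\kappa/4,\kappa/2)$. So such points lie in at most $7(1+N(\kappa/4,\kappa/2))$ rows.

Each such point also has a black path crossing $A(z;3\eta,L\eta)$. For fixed $L$ these events are finitely dependent. By (1) and Hoeffding's inequality, the largest number of them in one row has $L^2$ norm at most $CL^{-c}/\eta$ for small $\eta$. Cauchy–Schwarz and Lemma 2 give $u\le C_\kappa L^{-c}\eta$. Now let $L\to\infty$. ∎

### 3.2 Rewiring

**Lemma 4.** *Consider $\mathbb P$ or $\mathbb P_0$. For every $\varepsilon>0$ there are $\eta>0$ and flip-invariant events $\mathcal G_\rho$ of probability at least $1-\varepsilon$, determined by the leaves meeting $A(\rho,2\rho)$, with the following property. On $\mathcal G_\rho$ we have $N(\rho,2\rho)\le1/\eta$, and every link pattern has conditional probability at least $\eta$ given $\mathcal F_\rho$.*

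*Proof.* Take $\rho=1$. Let $z_1,\dots,z_k$ be the inner ends of the crossing arcs. By (1) and Lemma 3, applied in small squares away from the defect, these points are $\eta_1$-separated from each other and from the corners, except with probability as small as we wish.

Continue the $i$th arc beyond $z_i$. Suppose it leaves $B(z_i,\eta_1/10)$ before reaching $B(1-\eta_2)$. Then two arcs outside $B(1-\eta_2)$ start within $\eta_2$ of a point of its boundary and travel a distance of order $\eta_1$. Lemma 3 makes this unlikely for $\eta_2\ll\eta_1$.

Call $z_i$ the *port* of the sector to the left of the $i$th arc. Let $F_i$ be the event that a path of that sector's colour joins $z_i$ to $B(1-\eta_2)$ inside $B(z_i,\eta_1/10)$. Let $\mathcal G_1$ be the event that the ports are separated as above and that $\bigcap F_i$ has conditional probability at least $1/2$ given $\mathcal F_1$. By Markov's inequality, suitable $\eta_1,\eta_2$ make its probability at least $1-\varepsilon$.

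We use the following *extension construction*. Draw disjoint connected polygonal sets in $B(1)$, each attached to some ports of a single colour. Require monochromatic paths along thin neighbourhoods of these sets. At each port include a path parallel to the side, at depth between $\eta_2/3$ and $2\eta_2/3$, traversing $B(z_i,\eta_1/10)$. It meets every path realising $F_i$.

Given $\mathcal F_1$, the requirements for one polygonal set, including its events $F_i$, are monotone in the same direction. Requirements for different sets are independent. By (A3) and (A4), all hold with conditional probability bounded below. After rounding the ports to a fine grid, finitely many drawings suffice in each application, so the bound is uniform.

Now draw the desired link pattern in $B(1)$, representing each arc by the gap between the ports of its two sectors. In the twisted case, let the cut follow the free strand. In each region of the drawing, join the ports by a tree that avoids the free strand and $B(1/4)$. The ports of one tree have the same colour.

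When the construction succeeds, each region of the actual pattern contains a union of the prescribed groups of sectors. All patterns have equally many regions, so the two patterns agree. ∎

In the twisted case, the tree joining the two sectors beside the free arc separates $B(\rho/4)$ from the outer ends of all other crossing arcs. Thus $\mathbb P_0(N(\rho/4,2\rho)=1)\ge c$. By independence of scales,
$$\mathbb P_0(N(r,R)\ge3)\le C(r/R)^c.\tag{3}$$

### 3.3 Six arms and narrow passages

**Lemma 5.** *For fixed $R$ and $L\ge1$, we have $\mathbb P(N(L\delta,R)\ge6)=o(\delta^2)$.*

*Proof.* Use Lemma 4 with $\varepsilon=1/64$. Put $a(r,R)=\mathbb P(N(r,R)\ge6)$ and $g(r,R)=\mathbb P(\mathcal G_r,\,N(r,R)\ge6)$.

On the latter event, apply the extension construction to six alternating long arms. Draw a white closed curve consisting of the Euclidean circle of radius $r/2$ with three thin, equally spaced radial inlets reaching radius $r/20$. Attach its three circular arcs to the white arms. Lead each black arm to the bottom of the corresponding inlet.

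Translate this picture to $x\in B(R/8)$, with $r\le R/100$. The black arms belong to three distinct clusters of $B(R/2)$, each confined to its own inlet inside the circle. Let $d_1,d_2,d_3$ be the Euclidean distances to these clusters. In the disk of radius $r/40$ about $x$, they approximate the distances to the three tips. By a degree argument, $(d_1-d_2,d_1-d_3)$ vanishes somewhere in that disk, and the common distance there is of order $r$.

Three disjoint continua have at most two equidistant points. Otherwise the segments to nearest points would give a planar $K_{3,3}$. Each equidistant point accounts for boundedly many pairs $(r,x)$ with $r$ dyadic and $x\in r\mathbb Z^2$. Lemma 2 bounds the expected number of triples of clusters, so
$$\sum_{r\le R/100\text{ dyadic}}(R/r)^2g(r,R)\le C.$$

Decomposing according to the first $j$ for which $\mathcal G_{4^jr}$ occurs gives
$$a(r,R)\le\sum_{j:\,4^jr\le R/100}64^{-j}g(4^jr,R)+C(r/R)^3.$$
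Hence also $\sum_{r\le R}(R/r)^2a(r,R)\le C$, with $r$ dyadic. So there is $M$ such that every $R$ admits $r\in[R/M,R/2]$ with $a(r,R)\le\frac12(r/2R)^2$. Repeat with $r/2$ in place of $R$ and use independence. The number of steps before reaching scale $\delta$ tends to infinity, which proves the claim. ∎

**Lemma 6.** *The following hold with probability tending to one as $\delta\to0$.*

*(i) Under $\mathbb P_{x,y}$, with $x\ne y$ and $r>0$ fixed: for every loop $\mathcal K$ of diameter at least $r$, some path from $x$ to $y$ keeps distance greater than $\delta$ from $\mathcal K$.*

*(ii) Under $\mathbb P_x$, with $\rho$ and $x\in B(\rho/2)$ fixed: let $\mathcal K$ be the union of the chords of $V=B(2\rho)$ that meet $B(\rho)$, and stop $\gamma$ on $\partial V$. Then some path in $V$ joins the ends of $\gamma$ at distance greater than $\delta$ from $\mathcal K$.*

*Proof.* Fix a small $\varepsilon$. By (1), (3) and Lemma 3, outside an event whose probability is small with $\varepsilon$:

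- $\gamma\subset B(1/\varepsilon)$;
- $\mathcal K$ stays at distance greater than $\varepsilon$ from the defects;
- in (ii), $\mathcal K$ and $\gamma$ do not come within $2\varepsilon$ of a common point of $\partial V$.

Suppose the $\delta$-neighbourhood of $\mathcal K$ separates the ends of $\gamma$. Approximate a separating closed curve, or a separating crosscut of $V$, by segments of length at most $3\delta$. Their ends can be taken on $\mathcal K$, apart from the two ends of the crosscut. The path $\gamma$ crosses one segment $[z,z']$ an odd number of times.

The square $B(z,\varepsilon/2)$ avoids the defects and $\partial V$. By parity, $z$ and $z'$ lie on different chords of this square. A third chord is part of $\gamma$. Thus $N(z;4\delta,\varepsilon/2)\ge6$. By Lemma 5 and a union bound, such a point $z$ exists with probability $o(1)$. ∎

## 4 A Bessel-type inequality

From now on all lengths are fixed while $\delta\to0$. Every estimate is asserted for $\delta$ below a threshold that may depend on these lengths. It does not depend on the bounded functions and variables involved, which may vary with $\delta$.

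### 4.1 Charges

Let $k$ be odd. A *tripod diagram* is a noncrossing partition of $k$ points on a circle into pairs and one triple $(i_0,i_1,i_2)$, listed counterclockwise. Leaving $i_j$ free and pairing the other two gives a link pattern $\pi^j$. Let $\mathcal P_k$ be the complex span of the vectors $\sum_j\tau^j\mathbf 1_{\pi^j}$ over all tripod diagrams.

A bounded twisted variable $O$ is *charged with radius $r$* if it depends only on the leaves contained in $B(r)$ and, almost surely,
$$\big(\mathbb E_0[O\mathbf 1\{\pi_{r/4}=\pi\}\mid\mathcal F_{r/4}]\big)_\pi\in\mathcal P_k,\qquad k=N(r/4,r/2).$$
In particular $\mathbb E_0O=0$. We write $O_x$ for its translate.

**Lemma 7.** *(i) Every vector with coordinate sum zero lies in $\mathcal P_k+\overline{\mathcal P_k}$.*

*(ii) If $|x-y|>3r$ and $n$ counts the loops meeting both $B(x,r)$ and $B(y,r)$, then $\mathbb E_{x,y}[O_x\overline{O_y}\,n]=0$.*

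*Proof.* (i) The space contains the difference of any two patterns coming from one tripod diagram. It suffices to show that these moves connect all patterns. If $u$ is free, one move pairs $u$ with $u+1$. By induction, the patterns containing the pair $(u,u+1)$ are connected to each other. For $k\ge5$, some pattern contains both $(u,u+1)$ and $(u+2,u+3)$. Since $k$ is odd, all patterns are connected.

(ii) Condition on the leaves not contained in $B(x,r/4)$ or $B(y,r/4)$. The two interiors are then independent. By linearity we may insert one tripod diagram at each defect, and must show that $\sum_{j,l}\tau^{j-l}n(j,l)=0$.

Functions of $j$ alone or of $l$ alone do not contribute to this sum. We may therefore count all loops formed by the diagrams and the exterior arcs. These arcs, together with the pairs of the diagrams, match the six legs.

If just one strand joins the two tripods, the count is a constant plus $\mathbf 1\{j=j_0\}+\mathbf 1\{l=l_0\}$, and the sum vanishes. If three strands join them, planarity reverses their cyclic order. The count is then a constant plus $\mathbf 1\{j+l\equiv m\bmod 3\}$, and $\sum_j\tau^{2j-m}=0$. ∎

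### 4.2 Faces and holes

A *face of the plane* is either open side of an untwisted interface loop. A *face of a square* is a component $\Omega$ of its interior minus some chords, such that all chords on $\partial\Omega$ show the same colour towards $\Omega$. We call the face black or white accordingly. The *holes* of $\Omega$ are the components of
$$\Omega^-=\{z:B(z,\delta)\subset\Omega\}.$$

Consider disjoint faces, either bounded faces of the plane or faces of a square containing $A(u,u+3t)$. Then
$$\#\{\text{their holes crossing }A(u,u+3t)\}\le1+N(u,u+t)+N(u+2t,u+3t).\tag{4}$$
Indeed, choose a crossing path in each hole. Between two consecutive paths, the middle curve of the annulus comes within $\delta$ of the boundary of a face. This interface leaves the annulus without meeting any of the paths.

Fix a charged $O$ of radius $r$ with $|O|\le1$. For $x\in\Omega^-$ and a cut $p$ from $x$ ending outside $B(x,r)$, let $o(x;\Omega,p)$ be the mean of $O_x$, computed with the cut $p$, when the leaves contained in $\Omega$ are resampled. It vanishes if $B(x,r)\subset\Omega$.

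A face is specified by finitely many leaves, and the property of being a face does not depend on the leaves contained in it. By the multivariate Mecke formula [9, Theorem 4.4], this resampling therefore preserves expected sums over faces.

For $x$ in a hole $G$, let $o(x;\Omega)$ be the value for a *standard cut*. This cut runs in $G$ to infinity or, if $G$ is bounded, to a point whose distance from $x$ is within $\delta$ of the supremum. We choose it measurably and covariantly under translations. Put $o(x;\Omega)=0$ if $G$ or $\partial\Omega$ is contained in $B(x,4r)$. Suppressing $\Omega$ in the notation, define
$$\Phi_G(f)=\frac1r\int_Gf(x)\,o(x;\Omega)\,dx.$$

Call $x$ *$t$-simple* if $t\ge4r$ and $N(x;2r,t)\le2$.

**Lemma 8.** *Let $x$ be $t$-simple. Let $\Omega\ni x$ be a face of a square containing $B(x,t)$, or a side of a loop not contained in $B(x,t)$. Let $p$ end outside $B(x,t)$, with $p\cap B(x,t)\subset\Omega^-$. Then $o(x;\Omega,p)$ is zero if $B(x,2r)\subset\Omega$. Otherwise it depends only on the leaves meeting $B(x,t)$, and not on $\Omega$ or $p$.*

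*Proof.* In the second case, exactly one chord $\Gamma$ of $B(x,t)$ meets $B(x,2r)$, and it determines $\Omega\cap B(x,2r)$. Consider the union of $\Gamma$, of $B(x,2r)\setminus\Omega$, and of the leaves in $B(x,r)$ that are not resampled. This set is connected and avoids every cut allowed in the statement. Join the ends of two such cuts outside $B(x,t)$. The resulting closed curve has constant winding number on that set. So the change of cut flips all the retained leaves or none. ∎

We control the remaining points by
$$Z=\frac2r\operatorname{area}\{x\in B(\ell):x\text{ is not }\kappa\ell\text{-simple}\}.$$
Write the four-arm exponent of Lemma 2 as $1+c$ with $c<1$. Two points at distance $d$ both fail to be simple with probability at most $C_\kappa(r/d)^{2+2c}(d/\ell)^{1+c}$, by independence in disjoint annuli. Integrating gives
$$\|Z\|_2\le C_\kappa\,\ell\,(r/\ell)^c.\tag{5}$$
Below, $Z$ denotes such a variable for a sufficiently small fixed $\kappa$.

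### 4.3 Walls

Let $Q$ be a square with corners in $h\mathbb Z^2$, and let $s\ge10h$. *Depth* means distance from $\partial Q$, counted positively inside $Q$. Let $Q'$ consist of the points at depth at least $3h$, and let $J\subset\partial Q'\cap h\mathbb Z^2$.

Force a circuit in $A(v;0.6h,h)$, white for each $v\in\partial Q\cap h\mathbb Z^2$ and black for each $v\in J$. Each forcing acts on the leaves centred in $B(v,1.1h)$. It uses its own independent randomness, which is the same for all $J$. We proceed in nine rounds, according to the class of $v$ modulo $3h\mathbb Z^2$. Call the result $\omega^J$.

The law of $\omega^J$ has density bounded in terms of $\operatorname{diam}(Q)/h$. A region of diameter $O(h)$ is influenced by only $O(1)$ forcings, so there the density is $O(1)$. Whitening occurs only at depth less than $1.2h$, and blackening only between depths $1.8h$ and $4.2h$.

Consecutive white circuits intersect. Together they form the *wall*, whose white cluster we denote by $W^J$. The components of its complement are faces. A *new hole* is a hole of one of these faces that meets $Q$ and has diameter at least $3h$. Since the interiors of the white circuits cover a neighbourhood of $\partial Q$, new holes lie in $Q$ at depth greater than $\delta$. We write $\Phi_H^J$ for $\Phi_H$ computed in $\omega^J$.

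We say there is a *leak* if $N(v;2h,s)\ge4$ in the original configuration for some $v\in\partial Q'\cap h\mathbb Z^2$. By Lemma 2,
$$\mathbb P(\text{leak})\le C\,\frac{\operatorname{diam}Q}{h}\,(h/s)^{1+c}.\tag{6}$$

**Lemma 9.** *Let $\Omega$ be a black face of a square containing the $2s$-neighbourhood of $Q$, and let $G\not\subset Q$ be a hole of $\Omega$. Take $J=\{v:B(v,2h)\subset\Omega\}$, and suppose there is no leak. Then:*

*(i) every new hole meeting $G$ is contained in $G$;*

*(ii) every point of $W^J\cap\Omega\cap Q'$ is within distance $s$ of some $v\in(\partial Q'\cap h\mathbb Z^2)\setminus J$;*

*(iii) if $|f|\le1$ is supported in $B(\ell)$ and at depth at least $2s$, then*
$$\Big|\Phi_G(f)-\sum_{H\subset G\text{ new}}\Phi_H^J(f)\Big|\le Z.$$

*Proof.* The white sides of the chords of $\partial\Omega$ are never blackened. Those that meet $Q$ reach the wall, so they belong to $W^J$. This gives (i).

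For (ii), follow a white path from the given point to the wall. It first hits $\partial Q'$ within $h/2$ of a lattice point $v$ and later leaves $B(v,h)$. Hence $v\notin J$. Its initial part lies in $Q'$, so it was white originally and stays in $\Omega$. Thus $B(v,2h)$ meets both $\Omega$ and a chord of $\partial\Omega$. If the starting point were outside $B(v,s)$, this path and the white side of that chord would give a leak.

For (iii), let $x\in G$ have depth at least $2s$. By (ii), it lies in a new hole, which contains the initial part of a path in $G$ leading out of $Q$. The colouring near $x$ is unchanged. Moreover, $B(x,2r)$ meets $W^J$ exactly when it meets $\partial\Omega$. Apply Lemma 8 with $t=h$. ∎

White faces are treated with the colours exchanged.

### 4.4 The inequality

Let $|f|\le1$ be supported in $B(\ell)$, with $\ell\ge r$. A hole of a face of $B(2\ell)$ is *large* if it is not contained in $B(3\ell/2)$. Put
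$$\Psi_\ell(f)=\max\sum_{G\text{ large}}|\Phi_G(f)|,$$
where the maximum is over families of disjoint faces of $B(2\ell)$ and the sum is over their large holes. We use the same notation for translated squares.

**Proposition 10.** *With $C$ independent of $r$ and $\ell$,*
$$\|\Psi_\ell(f)\|_2\le C\ell\qquad\text{and}\qquad\mathbb E\sum_{\Omega,G}|\Phi_G(f)|^2\le C\ell^2,$$
*where the sum runs over all faces of the plane and their holes.*

*Proof.* Let $\mu(\ell)$ be the supremum over $\ell'\in[r,\ell]$ of $\limsup_{\delta\to0}\sup_{O,f}\|\Psi_{\ell'}(f)\|_2/\ell'$. Trivially $\mu(\ell)\le4\ell/r$. Put $\mu(\ell)=0$ for $\ell<r$.

*Step 1.* We show that
$$\mathbb E\sum_{\Omega,G}|\Phi_G(f)|^2\le C\ell^2\big(1+\mu(\ell/10)\big).\tag{7}$$
The left side equals
$$r^{-2}\iint f(x)\overline{f(y)}\;\mathbb E\sum_{\Omega:\,x\sim y}o(x;\Omega)\overline{o(y;\Omega)}\,dx\,dy,$$
where $x\sim y$ means that the two points lie in one hole. At most $N(x;r,3r/2)$ faces contribute. So pairs with $|x-y|\le1000r$ give at most $C\ell^2$.

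For the other pairs, let $p$ be a cut from $x$ to $y$ in their common hole. We claim that
$$\mathbb E\sum_{\Omega:\,x\sim y}o(x;\Omega,p)\overline{o(y;\Omega,p)}=\mathbb E_{x,y}[O_x\overline{O_y}\,n]+o(1)=o(1).\tag{8}$$
Freeze the uncoloured leaves and write $n$ as a sum over possible loops. By Lemmas 2 and 6, we may discard loops for which $x\not\sim y$. For each remaining loop, compute with its own cut $p$. This cut avoids all leaves meeting the loop, so the loop is a twisted interface exactly when it is an untwisted one. Now average over the leaves and resample those inside $\Omega$. The variables $O_x$ and $O_y$ use disjoint sets of leaves, which gives the first equality. The second is Lemma 7.

Put $\Delta_x=o(x;\Omega)-o(x;\Omega,p)$, and define $\Delta_y$ likewise. The product we need differs from that in (8) by
$$\Delta_x\overline{o(y;\Omega)}+o(x;\Omega)\overline{\Delta_y}-\Delta_x\overline{\Delta_y}.$$
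Let $t<|x-y|\le2t$. By Lemma 8, $\Delta_x=0$ when $x$ is $t/4$-simple. The last term therefore contributes at most $Cr^{-2}\ell^2t^2(r/t)^{2+2c}$.

For the first term, fix $x$ and cover the range of $y$ by boundedly many squares of radius $t/100$. In the double of such a square, $\Omega$ induces disjoint faces. The value of $\Delta_x$ is constant as $y$ ranges over one of their holes. Indeed, $p$ can be prolonged inside that hole, and its choice is otherwise immaterial because the complement of $\Omega$ is connected.

Hence $r^{-1}$ times the $y$-integral over this square is at most $2(\Psi+Z)$ in modulus, with $\Psi$ and $Z$ belonging to the square. These variables, the number $N(x;r,3r/2)$ and the event that $x$ is not simple are independent. The first term thus contributes at most
$$Cr^{-1}\ell^2(r/t)^{1+c}\,t\,\big(1+\mu(\ell/10)\big).$$
The second term is symmetric. Summing over dyadic $t$ proves (7).

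*Step 2.* Build walls on $Q=B(3\ell/2)$, with $s=\ell/100$. Let $E$ be the event that there is no leak and that the right side of (4) for $A(1.2\ell,1.35\ell)$ is at most $k$. Fix $k$ and $h/\ell$ so that $\mathbb P(E^c)\le1/400$. We may assume that $\ell/r$ is large.

On $E$, at most $k$ large holes of a disjoint family meet $B(\ell)$. Each is split by Lemma 9 into at most $k$ new holes meeting $B(\ell)$, since these also cross the annulus. Consequently
$$\Psi_\ell(f)\mathbf 1_E\le k^{3/2}\Big(\sum_J\sum_{H\text{ new}}|\Phi_H^J(f)|^2\Big)^{1/2}+kZ,$$
where both choices of wall colour are included. There are boundedly many $J$, and each $\omega^J$ has bounded density. So (7) applies to the right side.

On $E^c$, divide $B(\ell)$ into $100$ squares of radius $\ell/10$. By Lemma 8, $\Psi_\ell(f)$ is at most $Z$ plus the sum of the corresponding variables $\Psi_{\ell/10}$. The latter are independent of $E$. Together with (5), this gives
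$$\mu(\ell)\le C\sqrt{1+\mu(\ell/10)}+\tfrac12\mu(\ell/10).$$
Thus $\mu$ is bounded, and (7) completes the proof. ∎

## 5 Cardy's formula

### 5.1 Local perturbations

A *test for $B(\rho)$* is a twisted variable $\xi$ with $|\xi|\le1$ that is determined by $\mathcal F_\rho$ and $\pi_\rho$. It makes sense for every defect in $B(\rho/2)$. It is also a test for $B(z,\rho')$ whenever $B(z,2\rho')\subset B(\rho)$.

A *source of radius $\rho$* is a functional
$$\Lambda(\xi)=\int\mathbb E_x[g_x\xi]\,m(dx).$$
Here $m$ is a finite measure on $B(\rho/4)$, and the $g_x$ are uniformly bounded twisted variables depending on the leaves contained in $B(\rho/2)$. The source is *neutral* if $\Lambda(1)=0$. Let $\|\Lambda\|$ be the supremum of $|\Lambda(\xi)|$ over tests.

We have $\|\Lambda\|=\mathbb E_0\sum_\pi|v(\pi)|$, where $v(\pi)=\int\mathbb E_x[g_x\mathbf 1\{\pi_\rho=\pi\}\mid\mathcal F_\rho]\,m(dx)$. The vector $v$ depends only on the leaves meeting $A(\rho,2\rho)$. Hence, if $E$ is a twisted event determined by $\mathcal F_{3\rho}$,
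$$|\Lambda(\xi\mathbf 1_E)|\le\mathbb P_0(E)\|\Lambda\|.\tag{9}$$

Let $O,f,\ell$ be as in Section 4.4. Given complex numbers $b_e$ indexed by the four sides $e$ of $B(\ell)$, define a source of radius $4\ell$ by
$$\Lambda_{f,b}(\xi)=\frac1r\int f(x)\mathbb E_x[O_x\xi]\,dx+\sum_eb_e\int_e\mathbb E_x\xi\,|dx|.$$
Define $\Psi_\ell(f,b)$ like $\Psi_\ell(f)$, with $\Phi_G(f)$ replaced by $\Phi_G(f)+\sum_eb_e|G\cap e|$. Here $|G\cap e|$ denotes length.

**Lemma 11.** *For bounded $b$, every $k$ and every test $\xi$,*
$$|\Lambda_{f,b}(\xi\mathbf 1\{N(4\ell,8\ell)\le k\})|\le C_k\|\Psi_\ell(f,b)+Z\|_{3/2}+o(1).\tag{10}$$
*Moreover, $\|\Lambda_{f,0}\|\le C\ell$.*

*Proof.* Let $V=B(8\ell)$. Under $\mathbb P_x$, remove from the interior of $V$ the chords meeting $B(4\ell)$. Let $\Omega$ be the component containing $x$, and $\alpha$ the arc of $\partial\Omega\cap\partial V$ first hit by $\gamma$.

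By Lemma 6, at cost $o(1)$ we may require that $x$ be joined to $\alpha$ at distance greater than $\delta$ from these chords. Prolong such a path to infinity outside $V$ and use it as the cut. Then the chords are also untwisted interfaces. Since the cut and $\gamma$ leave through the same arc, the chords bounding $\Omega$ all show it the same colour. So $\Omega$ is an untwisted face.

Freeze the uncoloured leaves and sum over the values of $(\Omega,\alpha)$, choosing the cut separately for each. The point $x$ lies in a large hole $G$ of a face induced by $\Omega$ in $B(2\ell)$. Choose the cut for one point of $G$, and prolong it inside $G$ for the others. The prolongation meets only leaves contained in $\Omega\cap B(2\ell)$.

The pair $(\Omega,\alpha)$ takes a given value exactly when its bounding chords are interfaces and a single crossing arc of $A(4\ell,8\ell)$ lies in $\Omega$, ending on $\alpha$. This event, and on it $N(4\ell,8\ell)$ and $\xi$, are determined by the leaves not contained in $\Omega\cap B(4\ell)$. They do not depend on $x\in G$.

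Resampling the remaining leaves replaces $O_x$ by $o(x;\Omega,p)$. By Lemma 8, each pair $(\Omega,\alpha)$ now contributes at most $\Psi_\ell(f,b)+Z$. In the untwisted configuration there are at most $(k+1)(1+N(4\ell,8\ell))^k$ relevant pairs. Hölder's inequality and Lemma 2 give (10).

For the last claim, use (10) and Proposition 10 on $\{N(4\ell,8\ell)\le k\}$. On the complement, split $f$ into $100$ pieces $f_i$ supported on squares of radius $\ell/10$, and use (9). For large $k$,
$$\|\Lambda_{f,0}\|\le C_k\ell+\tfrac1{20}\sum_i\|\Lambda_{f_i,0}\|.$$
Induction on the scale, starting from the trivial bound for $\ell\le10r$, finishes the proof. ∎

**Lemma 12.** *Let $\Lambda$ be neutral of radius $\rho$. There are charged variables $O^{(j)},\widetilde O^{(j)}$ of radius $4^{j+1}\rho$, bounded by $C8^{-j}\|\Lambda\|$, such that every test $\xi$ for $B(4^{m+1}\rho)$ satisfies*
$$\Big|\Lambda(\xi)-\sum_{j=1}^m\mathbb E_0\Big[\Big(O^{(j)}+\overline{\widetilde O^{(j)}}\Big)\xi\Big]\Big|\le8^{-m}\|\Lambda\|.$$

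*Proof.* Use Lemma 4 with $\varepsilon=1/8$. Let $E_j$ be the event that $j\ge1$ is the first index for which $\mathcal G_{4^j\rho}$ holds. Put
$$v_j(\pi)=\int\mathbb E_x[g_x\mathbf 1_{E_j}\mathbf 1\{\pi_{4^j\rho}=\pi\}\mid\mathcal F_{4^j\rho}]\,m(dx).$$
Since $g_x$ is independent of all these annuli, neutrality gives $\sum_\pi v_j(\pi)=0$. As in (9), $\sum_\pi|v_j(\pi)|\le8^{1-j}\|\Lambda\|$.

By Lemma 7, write $v_j=u_j+\overline{\widetilde u_j}$ with $u_j,\widetilde u_j\in\mathcal P_k$. As $k$ is bounded on $\mathcal G_{4^j\rho}$, this costs only a constant factor in norm. On that event define $O^{(j)}$ as $u_j(\pi)$ divided by the conditional probability of $\pi$, evaluated at $\pi=\pi_{4^j\rho}$. Set it to zero elsewhere, and define $\widetilde O^{(j)}$ likewise. Lemma 4 bounds the denominators. The error comes from the event that none of $E_1,\dots,E_m$ occurs, and is bounded by (9). ∎

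The next lemma is proved in Section 6.

**Lemma 13.** *For every $\varepsilon\in(0,1)$ there is a finite set $\mathcal L\subset[1,\infty)$ with the following property. For every charged $O$ of radius $r$ with $|O|\le1$, there are $\ell\in r\mathcal L$, $\ell'\in[(1-\varepsilon)\ell,\ell]$ and numbers $b_e$ such that*
$$|b_e|\le C,\qquad\sum_eb_e=0,\qquad\|\Lambda_{\mathbf 1_{B(\ell')},b}\|\le\varepsilon\ell.$$
*Here $C$ does not depend on $\varepsilon$.*

### 5.2 The observable

Let $D$ be a Jordan polygon with axis-parallel sides and counterclockwise marks $a_0,a_1,a_2\in\partial D$. We take all vertices and marks rational.

Under $\mathbb P_x$ with $x\in D$, colour the outside of $\partial D$ so that the colour changes at the marks and wherever the cut crosses. There are two ways to do this. Add to the interfaces in $D$ those parts of $\partial D$ where the inner and outer colours differ. The defect path then ends at some mark $a_j$. Let $\xi_D$ be the average of $\tau^j$ over the two colourings, and put
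$$F_D^\delta(x)=\mathbb E_x\xi_D.$$

The variable $\xi_D$ is a test for every $B(x,\rho)$ with $B(x,2\rho)\subset D$. For charged $O$ with $B(x,r)\subset D$,
$$\mathbb E_x[O_x\xi_D]=0.\tag{11}$$
To see this, insert a tripod diagram. If only one leg reaches a mark, the endpoint of the defect path does not depend on which leg is free. If all three do, their cyclic order is preserved, and $\sum_j\tau^j\tau^{j+m}=0$.

For nearby $x,x'$, prolong the cut by the segment between them. The endpoints of the two defect paths agree whenever a surrounding annulus in $D$ is crossed by only one arc. By (3), locally in $D$,
$$|F_D^\delta(x)-F_D^\delta(x')|\le C(|x-x'|+\delta)^c.$$
Thus every sequence $\delta\to0$ has a subsequence along which $F_D^\delta\to F_D$ locally uniformly for all marked polygons. Fix such a subsequence. By (3), the rule used inside $B(x,\delta)$ does not affect the limit. Hence (A1) gives
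$$F_{iD}(ix)=F_D(x).\tag{12}$$

**Lemma 14.** *The function $F_D$ extends continuously to $\overline D$. It sends $a_j$ to $\tau^j$ and the arc $a_ja_{j+1}$ into $[\tau^j,\tau^{j+1}]$. For $w$ in the open arc $a_0a_1$, the probability of a black crossing from $a_0w$ to $a_1a_2$ converges along the subsequence to $|F_D(w)-1|/|\tau-1|$.*

*Proof.* For $x$ near $w$, let the cut go straight to $w$ and continue outside $D$. Outside a small square about $w$, the colouring is untwisted and the four boundary arcs have alternating colours.

In the untwisted model, either $a_0w$ is joined to $a_1a_2$ in their colour, or $wa_1$ is joined to $a_2a_0$ in theirs. By (1), the crossing avoids the small square with probability close to one. In the first case it forces the defect path to end at $a_1$, and in the second at $a_0$. Letting $\delta\to0$ and then $x\to w$ proves the assertion at $w$. The other arcs are treated alike.

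For $x$ near $a_j$, let the cut leave $D$ near $a_j$. With probability close to one, a circuit around $a_j$ in the colour of the two adjacent arcs forces the endpoint to be $a_j$. So $F_D$ has a limit at every boundary point, and the extension is continuous. ∎

### 5.3 Proof of Theorem 1

Let $f\in C_c^\infty(D)$ be real and $\xi\in\{\xi_D,\overline{\xi_D}\}$. For charged $O$ of radius $r$, and for a source $\Lambda$ of radius $\rho$ with translates $\Lambda_x$, put
$$R(f,O,\xi)=\frac1r\int f(x)\mathbb E_x[O_x\xi]\,dx,\qquad R(f,\Lambda,\xi)=\frac1\rho\int f(x)\Lambda_x(\xi)\,dx.$$
Cover the support of $f$ by finitely many small squares. Lemma 11 gives $|R(f,O,\xi)|\le C\|f\|_\infty\|O\|_\infty$ for small $r$, with $C$ depending only on $D$ and a compact set containing the support.

For neutral $\Lambda$, apply Lemma 12 with $4^m\rho$ a fixed small length. This gives
$$R(f,\Lambda,\xi)=\sum_{j=1}^m4^{j+1}\Big(R(f,O^{(j)},\xi)+\overline{R(f,\widetilde O^{(j)},\overline\xi)}\Big)+\text{error},\tag{13}$$
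with error at most $C_f\sqrt\rho\,\|\Lambda\|$. The $j$th term is at most $C_f2^{-j}\|\Lambda\|$. In particular, $|R(f,\Lambda,\xi)|\le C_f\|\Lambda\|$.

Apply this bound to the source of Lemma 13 divided by $\ell$, with $r$ so small that $\ell\le\varepsilon$. We obtain
$$\Big|R\Big(\frac{f*\mathbf 1_{B(\ell')}}{4\ell^2},O,\xi\Big)+\frac1{4\ell^2}\int\mathbb E_z\xi\,\sum_eb_e\int_ef(z-u)\,|du|\,dz\Big|\le C_f\varepsilon.$$
Expand $f$ to first order and use $\sum b_e=0$. With $n_e$ the outer unit normals and $b=\frac12\sum b_en_e\in\mathbb C^2$, this becomes
$$\Big|R(f,O,\xi)-\int\mathbb E_z\xi\;b\cdot\nabla f(z)\,dz\Big|\le C_f\varepsilon.\tag{14}$$
The vector $b$ is bounded and does not depend on $D$, $f$ or $\xi$.

Let
$$\mathcal B=\{b\in\mathbb C^2:b\cdot\nabla F_D=0\text{ weakly for every marked polygon }D\}.$$
Suppose $\mathcal B=\{0\}$. Then there are finitely many pairs $(D_i,f_i)$ with
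$$|b|\le C\sum_i\Big|\int F_{D_i}\,b\cdot\nabla f_i\Big|\qquad\text{for all }b\in\mathbb C^2.$$
By (11) and (14), the vector attached to any $O$ satisfies $|b|\le C\varepsilon$ once $r$, and then $\delta$, are small. Using (14) with $\xi=\overline{\xi_D}$, we conclude that for every $D$ and $f$,
$$\lim_{r\to0}\limsup_{\delta\to0}\sup_{|O|\le1}|R(f,O,\overline{\xi_D})|=0.\tag{15}$$

Now take the neutral source $\Lambda=\mathbb E_{\rho u/4}-\mathbb E_0$, with $u$ a coordinate vector. By (11), (13), (15) and dominated convergence in $j$, the quantity $R(f,\Lambda,\xi_D)$ tends to zero as $\delta\to0$ and then $\rho\to0$. But its limit is $-\frac14\int F_D\,\partial_uf$. So $F_D$ is constant, contradicting Lemma 14.

Therefore $\mathcal B\ne\{0\}$. By (12), it is invariant under rotation by $\pi/2$, so it contains $(1,i)$ or $(1,-i)$. By Weyl's lemma, $F_D$ is holomorphic or antiholomorphic. Its boundary values wind once, positively, around the triangle with vertices $1,\tau,\tau^2$. By the argument principle, $F_D$ is the conformal map onto that triangle with $F_D(a_j)=\tau^j$. This identifies every subsequential limit, and Lemma 14 proves the theorem for our polygons.

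The passage to a Jordan quadrilateral is the usual approximation; see [3, Section 7.2]. In a Schoenflies chart, take a slightly longer and narrower quadrilateral and approximate it by a rational polygon. Every crossing of this polygon contains a crossing of the original quadrilateral. By Radó's theorem on the convergence of conformal maps, its Cardy value can be made arbitrarily close to the original one. This gives the lower bound. The same argument for white crossings between the other two arcs gives the upper bound. ∎

## 6 Proof of Lemma 13

We use the walls of Section 4.3 on $Q=B(\ell)$, with
$$s=\ell/n,\qquad h=\ell/(3n^a),\qquad\ell'=\ell-2s.$$
Here $a\ge2$ is a fixed integer, large enough that (6) tends to zero as $n\to\infty$. We write $\varepsilon_n$ for any quantity tending to zero with $n$. The idea is that $\Phi_H^J(1)$ is negligible for every new hole, so the contribution of the interior must cancel that of the wall.

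### 6.1 Choice of scale

Put $\ell_j=r(3n^a)^j$ for $j_0<j\le2j_0$. Let $m_j$ be the expected sum of $|\Phi_G(1)|^2$, per unit area, over the bounded holes of faces of the plane with diameter in $[3\ell_{j-1},3\ell_j)$. Holes are located by their barycentres. Apply Proposition 10 to the indicator of a square much larger than $\ell_{2j_0}$. By stationarity, $\sum_jm_j\le C$.

Choose $\ell=\ell_j$ with $m_j\le C/j_0$, and rescale so that $\ell=1$. The new holes lie in $Q$ and have diameters in the selected range. By (4), their number has mean at most $C_n$. The number of sets $J$ and the densities of the $\omega^J$ are also at most $C_n$. Taking $j_0$ large in terms of $n$, Cauchy–Schwarz gives
$$\mathbb E\max_J\sum_{H\text{ new}}|\Phi_H^J(1)|\le C_nj_0^{-1/2}\le\varepsilon_n.\tag{16}$$

We also have $r\le h^{j_0}$. Consider the points of $Q$ that are not $10^{-4}h$-simple in the original configuration or in some $\omega^J$. By (5), for large $j_0$ they contribute at most $h$ in $L^2$ to any integral below. By Lemma 8 we may therefore change cuts, or delete these points, without further comment.

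### 6.2 The contribution of a straight wall

Along each side $e$, away from the corners, divide the points of depth between $0$ and $6h$ into columns $T$ of width $3h$. Put
$$Y_T^J=\sum_{H\text{ new}}\Phi_H^J(\mathbf 1_T),$$
deleting from the integrals the points that are not $h$-simple in $\omega^J$.

Cover $T$ by boundedly many squares of radius $h/100$. New holes are large for these squares. Only boundedly many local choices of $J$ matter, and each has bounded local density. Proposition 10 gives
$$\big\|\max_J|Y_T^J|\big\|_2\le Ch.\tag{17}$$

By Lemma 8, $Y_T^J$ is determined by the leaves of $\omega^J$, and by the set $W^J\cap Q$, within distance $5h$ of $T$. Membership of $W^J$ is not a local property, and we deal with this next.

A *rib* is a path in the original configuration that runs from depth $-2h$ to depth $3h$ within a strip of width $2h$. It must consist of a white path at depth less than $1.8h$, followed by a black path at depth greater than $1.2h$. A rib survives all forcings, and its white part meets the wall.

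Each strip contains a rib with probability at least $c$. Indeed, centre a square of radius $h/10$ at depth $1.5h$. By (A4), with probability bounded below, a white arm reaches it from depth $-2h$ and a black arm from depth $3h$, in thin tubes. We may also require the event of Lemma 4, with $\varepsilon$ small. Use the extension construction to join all white sectors. An interface bounding the sector of the black arm is then connected to both arms, which gives a rib.

Let $m=\lceil\sqrt{s/h}\,\rceil$. Let $E_T$ be the event that $T$ has a rib on each side, at distance between $10h$ and $mh$. Then $\mathbb P(E_T^c)\le Ce^{-cm}$.

Suppose that $E_T$ holds and that, within distance $(m+100)h$ of $T$,
$$J\text{ contains all lattice points of }\partial Q',\quad\text{and }W^J\text{ avoids }Q'.\tag{18}$$
Follow a white path in $W^J$ from a point of $Q$ near $T$. It cannot leave the stretch between the two ribs without meeting the wall or the white part of a rib. So $W^J\cap Q$ near $T$ is determined locally.

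Condition (18) holds when $J$ is the full set $J^*$. It follows that $Y_T=Y_T^{J^*}\mathbf 1_{E_T}$ depends only on the randomness within distance $(m+100)h$ of $T$. Moreover, $Y_T^J\mathbf 1_{E_T}=Y_T$ whenever (18) holds.

Along a side $e$, away from the corners, the $Y_T$ are identically distributed and $Cm$-dependent. Define
$$b_e=\mathbb EY_T/(3h).$$
By (17), $|b_e|\le C$. For the columns along a segment of length $2s$,
$$\mathbb E\Big|\sum_TY_T-2sb_e\Big|+\sum_T\mathbb E\big[\max_J|Y_T^J|\,;E_T^c\big]\le Cs\big(\sqrt{mh/s}+e^{-cm}\big)\le\varepsilon_ns.\tag{19}$$
By colour symmetry, walls of the opposite colour give the same numbers $b_e$.

### 6.3 Summation along the wall

Let $\Omega$ be a black face of $B(2)$ and $G$ a large hole. Take $J$ as in Lemma 9, and assume there is no leak. Let $\mathcal H$ consist of the new holes contained in $G$ that have a point at depth at most $6h$ or at least $2s$. Tile the frame $Q\setminus B(\ell')$ by squares $S$ of side $2s$. By Lemma 9, up to the error $Z$,
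$$\sum_{H\in\mathcal H}\Phi_H^J(1)=\Phi_G(\mathbf 1_{B(\ell')})+\sum_S\sum_{H\in\mathcal H}\Phi_H^J(\mathbf 1_S).\tag{20}$$

Call $S$ *regular* if it is at distance at least $4s$ from the corners and no original interface joins its $2s$-neighbourhood to distance $1/2$. This notion does not depend on $\Omega$ or $G$. Apart from boundedly many squares near the corners, $S$ is irregular with probability at most $Cs^c$, by (1).

**Regular squares.** The $2s$-neighbourhood of $S$ avoids $\partial\Omega$. So $S$ is either disjoint from $G$, in which case it contributes nothing, or contained in $G$.

In the second case, Lemma 9(ii) shows that $W^J$ avoids $Q'$ within distance $s/2$ of $S$. Thus (18) holds for all columns in $S$, and the integrand vanishes at depth greater than $6h$. By Lemma 9(i), the contribution of $S$ is $\sum_{T\subset S}Y_T^J$.

In both cases, (19) shows that the contribution differs from $b_e|G\cap e\cap S|$ by at most a random variable of mean $\varepsilon_ns$ that does not depend on $\Omega$ or $G$.

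**Irregular squares.** Cover $S$ by squares whose radius is between $1/400$ and $1/100$ times the larger of $h$ and their depth. This can be done with radii summing to at most $Cs\log(1/h)$.

Every $H\in\mathcal H$ meeting one of these squares is large for it. Indeed, $H$ has diameter at least $3h$, and it either reaches depth $6h$ or has diameter at least $s/2$, by Lemma 9(ii). Near the wall we argue as in (17). At depth greater than $6h$, the doubled squares are unaffected by the forcings.

By Proposition 10, the contribution of $S$ is therefore bounded, uniformly in $\Omega$ and $G$, by a variable of $L^2$ norm at most $Cs\log(1/h)$. By Cauchy–Schwarz, all irregular squares together contribute at most $Cs^c\log(1/h)=\varepsilon_n$ in expectation. The same bound holds for their terms $b_e|G\cap e\cap S|$.

### 6.4 Conclusion

Let
$$\Delta=\max_{\Omega,G}\Big|\Phi_G(\mathbf 1_{B(\ell')})+\sum_eb_e|G\cap e|\Big|,$$
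where the maximum is over the faces of $B(2)$ of either colour and their large holes. By (16), (20) and the estimates above, $\mathbb E[\Delta;\text{no leak}]\le\varepsilon_n$. Since $\|\Delta\|_2\le C$, the bound (6) gives $\mathbb E\Delta\le\varepsilon_n$.

Take for $\Omega$ the whole interior of $B(2)$. Then $\Phi_G(\mathbf 1_{B(\ell')})=0$ and $|G\cap e|=2$ for every $e$, so $|\sum_eb_e|\le\varepsilon_n$. After subtracting their average, we may assume $\sum_eb_e=0$.

By (4) and Lemma 2, the number of large holes of a disjoint family that meet $Q$ is bounded by a variable with bounded moments. Hence $\Psi_1(\mathbf 1_{B(\ell')},b)$ tends to zero in probability as $n\to\infty$. It is bounded in $L^2$ by Proposition 10, so its $L^{3/2}$ norm is at most $\varepsilon_n$.

Apply (10) on the event $\{N(4,8)\le k\}$. On its complement, split the source into pieces as in the proof of Lemma 11 and use (9). This yields
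$$\|\Lambda_{\mathbf 1_{B(\ell')},b}\|\le C_k\varepsilon_n+C\,\mathbb P_0(N(4,8)>k)+o(1).$$
Choose first $k$, then $n$ and $j_0$, and finally $\delta$. The right side is then at most $\varepsilon$, and $2s\le\varepsilon$. The ratio $\ell/r$ belongs to the finite set $\{(3n^a)^j:j_0<j\le2j_0\}$. This proves Lemma 13 and completes the proof of Theorem 1. ∎

## References

[1] D. Ahlberg, V. Tassion and A. Teixeira. Sharpness of the phase transition for continuum percolation in $\mathbb R^2$. *Probab. Theory Related Fields* 172, 2018.

[2] I. Benjamini and O. Schramm. Exceptional planes of percolation. *Probab. Theory Related Fields* 111, 1998.

[3] B. Bollobás and O. Riordan. *Percolation*. Cambridge University Press, 2006.

[4] J. Cardy. Critical percolation in finite geometries. *J. Phys. A* 25, 1992.

[5] C. Hirsch. A Harris-Kesten theorem for confetti percolation. *Random Structures Algorithms* 47, 2015. arXiv:1204.5837.

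[6] H. Kesten. Scaling relations for 2D-percolation. *Comm. Math. Phys.* 109, 1987.

[7] M. Khristoforov and S. Smirnov. Percolation and O(1) loop model. arXiv:2111.15612.

[8] L. Köhler-Schindler and V. Tassion. Crossing probabilities for planar percolation. *Duke Math. J.* 172, 2023.

[9] G. Last and M. Penrose. *Lectures on the Poisson Process*. Cambridge University Press, 2017.

[10] T. Müller. The critical probability for confetti percolation equals 1/2. *Random Structures Algorithms* 50, 2017. arXiv:1504.07879.

[11] OpenAI. Cardy's formula for critical Poisson–Voronoi percolation. Preprint, September 2026, github.com/openai/math.

[12] O. Schramm and S. Smirnov. On the scaling limits of planar percolation. With an appendix by C. Garban. *Ann. Probab.* 39, 2011.

[13] S. Smirnov. Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits. *C. R. Acad. Sci. Paris Sér. I Math.* 333, 2001.

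[14] J. van den Berg and P. Nolin. On the four-arm exponent for 2D percolation at criticality. In *In and Out of Equilibrium 3*, Birkhäuser, 2021.

[15] A. Weinrib. Long-range correlated percolation. *Phys. Rev. B* 29, 1984.
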